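\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{subsection}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\gc}{\hat{\mathfrak{g}}_{crit}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\AC}{\mathcal{A}_{crit}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\VS}{\mathbf{V}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
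\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Gr}{Gr}

\title[Ordinary modules for chiral algebras of class $\mathcal S$]{Twisted global sections and ordinary modules for the chiral algebras of class $\mathcal S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\VS_b$ be the chiral algebra of class $\mathcal S$ attached to a simple, simply connected group $G$ and a sphere with $b\geq 2$ punctures. Using twisted global section functors, we show that the category of $G[[t]]^b$-integrable $\VS_b$-modules is equivalent to the category of representations of the Langlands dual group. This yields the classification and the characters of all ordinary modules. For even $b\geq 6$ their intertwining operators are not associative. Taking $G=SL_2$, we disprove the conjecture of Arakawa, Creutzig and Feigin that the ordinary modules of a self-dual quasi-lisse vertex operator algebra form a vertex tensor category.
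\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}
Let $V$ be a vertex operator algebra. It is called \emph{quasi-lisse} if it is finitely strongly generated and its associated variety has finitely many symplectic leaves. In \cite{AK} it is shown that such an algebra has finitely many simple ordinary modules. The following is Conjecture 1 of Arakawa, Creutzig and Feigin \cite{ACF}.

\begin{conj}\label{conj}
Let $V$ be a finitely strongly generated, self-dual, quasi-lisse vertex operator algebra of CFT type. Then the category of ordinary $V$-modules is a vertex tensor category.
\end{conj}

Vertex tensor structures are known for $C_2$-cofinite algebras \cite{H} and for ordinary modules of affine vertex algebras at admissible levels \cite{CHY}. More recently, Huang constructed a braided monoidal structure on the $C_1$-cofinite modules of any vertex operator algebra; see the account in \cite{McR}. That result does not decide Conjecture \ref{conj}, since an ordinary module need not be $C_1$-cofinite.

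\subsection{}
Let $G$ be a simple, simply connected complex group with Lie algebra $\g$. Put $K=G[[t]]$, and let $\gc$ be the affine Kac--Moody algebra at the critical level. The genus zero \emph{chiral algebras of class $\mathcal S$} are conformal vertex algebras $\VS_b$ containing $b$ commuting copies of the $\gc$-currents. They were predicted in \cite{BPRR} and constructed by Arakawa \cite{A}.

Their ordinary modules are known in a few small cases. For $(G,b)=(SL_2,3)$, $(SL_2,4)$ and $(SL_3,3)$, the algebra $\VS_b$ is a $\beta\gamma$-system, $L_{-2}(D_4)$ and $L_{-3}(E_6)$ respectively \cite{A}, and the vacuum is the only simple ordinary module (see \cite{AM} for the last two). The localization theorem of \cite{ADS} treats module categories of a family of chiral Hamiltonian reductions that includes $L_{-2}(D_4)$.

For general $(G,b)$, physics suggests a source of modules, namely the vortex surface defects of \cite{GRR}. C\'ordova, Gaiotto and Shao \cite{CGS} proposed to realize them by spectral flow followed by Drinfeld--Sokolov reduction. For $SL_2$, evidence that their indices are characters is given in \cite{ZPW,PY}. To our knowledge, it was not known whether these modules are simple, or whether there are others.

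\subsection{}
The purpose of this paper is to classify the ordinary $\VS_b$-modules for all $G$ and $b$, and to deduce that Conjecture \ref{conj} is false.

Our tool comes from the work of Chen and Fortuna \cite{CF}, which extends \cite{FG1}. The algebra $\VS_2$ is the algebra $\DD$ of chiral differential operators on $G$. Its modules that are integrable for one copy of $K$ are the critically twisted $D$-modules on the affine Grassmannian. In \cite{CF} such a module is studied through the \emph{twisted global section functors} $\Hom(\VV^\lambda,-)$, where $\VV^\lambda$ is a Weyl module. A chiral Kashiwara lemma shows that these functors are exact, and it describes the rest of the module in terms of them.

We carry this over to $\VS_b$. Let $\CC_b$ be the category of $K^b$-integrable $\VS_b$-modules. Each $M\in\CC_b$ is a direct sum of blocks $M^\lambda$, indexed by the dominant weights $\lambda$, according to its support over the Feigin--Frenkel center. We put
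\[
\Gamma^\lambda(M)=\Hom_{\gc^{\,b}}(\VV^\lambda\otimes\cdots\otimes\VV^\lambda,M).
\]
The Kashiwara lemma recovers the size of $M^\lambda$ from $\Gamma^\lambda(M)$. Whether $M$ is ordinary then depends on how the lowest weight of $\Gamma^\lambda(M)$ varies with $\lambda$.

\subsection{Statement of the Main Theorem}
Let $\check G$ be the Langlands dual group. Its irreducible representations $\check E_\nu$ are indexed by the set $Q^\vee_+$ of dominant elements of the coroot lattice of $G$. For $\nu\in Q^\vee_+$, let $M_\nu$ be the Drinfeld--Sokolov reduction of $\VS_{b+1}$ twisted by $\nu$ (see \S\ref{vortex}). In particular $M_0=\VS_b$. Set
\[
\chi_{\nu,\lambda}(q)=\sum_\mu\dim\check E_\nu(\mu)\,q^{-\pr{\lambda+\rho}{\mu}},
\]
where $\check E_\nu(\mu)$ is the $\mu$-weight space.

\begin{thm}\label{main}
Let $b\geq2$.
\begin{enumerate}
\item The modules $M_\nu$, $\nu\in Q^\vee_+$, are simple and pairwise non-isomorphic, and every object of $\CC_b$ is a direct sum of them. Thus $\CC_b$ is equivalent to $\operatorname{Rep}(\check G)$ as an abelian category.
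\item Each $\Gamma^\lambda$ is exact and faithful on $\CC_b$, and $\ch M_\nu^\lambda=\chi_{\nu,\lambda}(q)\ch\VS_b^\lambda$.
\item The module $M_\nu$ is ordinary if and only if
\begin{equation}\label{window}
\pr{\varpi_i}{\nu}<(b-2)\pr{\varpi_i}{\rho^\vee}\qquad\text{for all fundamental weights }\varpi_i.
\end{equation}
In that case its lowest weight is $-\pr{\rho}{\nu}$, with multiplicity one. Every grading-restricted generalized $\VS_b$-module is a finite direct sum of ordinary modules $M_\nu$.
\end{enumerate}
\end{thm}

For $G=SL_2$ there are $\lfloor(b-1)/2\rfloor$ simple ordinary modules. For $b=3$ there is one when $G=SL_3$, and there are two when $G=SL_4$. For $b\geq5$ and any $G$, the coroot $\theta^\vee$ of the highest root satisfies \eqref{window}, because $2\rho^\vee-\theta^\vee$ is a non-negative combination of simple coroots.

\begin{thm}\label{counter}
Let $b$ be even.
\begin{enumerate}
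\item Suppose that \eqref{window} has a non-zero solution, as it does for $b\geq6$. Then intertwining operators among ordinary $\VS_b$-modules are not associative. Hence these modules do not form a vertex tensor category.
\item For $G=SL_2$ and $b\geq6$, the algebra $\VS_b$ is simple and satisfies all the hypotheses of Conjecture \ref{conj}. Its only $C_1$-cofinite simple ordinary module is $\VS_b$.
\end{enumerate}
\end{thm}

The first counterexample is $G=SL_2$, $b=6$. It has central charge $-34$ and two simple ordinary modules, of lowest weights $0$ and $-1$. Theorem \ref{counter} does not contradict \cite[Conjecture 1.1]{CMY}, which concerns only $C_1$-cofinite modules.

The proof of Theorem \ref{main} compares $\CC_b$ with $\CC_2$, which is described by the geometric Satake equivalence. It has two steps:
\begin{itemize}
\item Drinfeld--Sokolov reduction $\CC_b\to\CC_{b-1}$ is fully faithful. This uses the exactness and faithfulness of $\Gamma^0$.
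\item The module $M_\nu$ reduces to the intersection cohomology module of a Schubert variety. This uses all the functors $\Gamma^\lambda$ at once: their lowest weights determine the support.
\end{itemize}

\subsection{}
Section \ref{s1} states the results that we quote. In Section \ref{s2} we extend the Kashiwara lemma to $\VS_b$ and compute the character of $M_\nu$. In Section \ref{s3} we prove full faithfulness and reduce Theorem \ref{main} to Proposition \ref{ident}, which is proved in Section \ref{s4}. Sections \ref{s5} and \ref{s6} prove the two parts of Theorem \ref{counter}.

\subsection{Conventions}
Modules over vertex algebras are weak modules, and \emph{weight} without qualification means $L_0$-eigenvalue. A module is \emph{ordinary} if $L_0$ is semisimple, with finite-dimensional eigenspaces and with spectrum bounded below in each coset of $\bZ$. Allowing generalized eigenspaces gives the \emph{grading-restricted generalized} modules. We write $T=L_{-1}$ and $x_n=xt^n$ for $x\in\g$.

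We fix $\g=\n_-\oplus\h\oplus\n$, with Weyl group $W$ and set of dominant weights $P_+$. The Weyl module $\VV^\lambda$ is induced from the irreducible $\g$-module of highest weight $\lambda$, placed in degree $0$. Characters record $L_0$ by the variable $q$, together with the $\h$-weights for all copies of $\g$ that act.

\section{Spherical modules and the chiral algebras of class $\mathcal S$}\label{s1}

\subsection{The center}
Let $\AC$ be the affine vertex algebra at the critical level and $\zz$ its center. Let $\ZZ$ be the center of the completed enveloping algebra; it is topologically generated by the modes of $\zz$. By \cite{FG3}, $\zz_\lambda:=\End(\VV^\lambda)$ is a quotient $\ZZ/I_\lambda$, and $\VV^\lambda$ is free over it. The algebra $\zz_\lambda$ is polynomial, with finitely many generators in each positive degree, and $\zz_0=\zz$. We write $\Omega_\lambda$ for its graded module of K\"ahler differentials.

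Let $\KL$ be the category of $K$-integrable $\gc$-modules. By \cite{FG2}, each $M\in\KL$ is a direct sum of \emph{blocks} $M^\lambda$, $\lambda\in P_+$, where $M^\lambda$ is the union of the submodules
\[
F_kM^\lambda=\{m\in M\mid I_\lambda^{k+1}m=0\},\qquad k\geq0.
\]
We denote the successive quotients by $\gr_kM^\lambda$.

\subsection{Drinfeld--Sokolov reduction}
Let $\Lambda$ be the ghost vertex superalgebra of $\n$, generated by fields $\psi_\alpha,\psi^*_\alpha$. Let $(M\otimes\Lambda,d)$ be the Drinfeld--Sokolov complex of $M$, and $\Psi(M)$ its zeroth cohomology. If $m$ is killed by $\n[[t]]$, then $m\otimes\one$ is a cocycle. We write $[m]$ for its class.

\begin{thm}[\cite{FG3,FG4}]\label{FG}
For $M\in\KL$ the complex has cohomology only in degree $0$. The functor $\Psi$ is an exact $\ZZ$-linear equivalence from $\KL$ to the category of discrete $\ZZ$-modules supported on the ind-scheme of unramified opers. The module $\Psi(\VV^\lambda)$ is free of rank one over $\zz_\lambda$, generated by the class of the highest weight vector.
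\end{thm}

It follows that $m\mapsto[m]$ is an isomorphism
\begin{equation}\label{hom}
\Hom_{\gc}(\VV^\lambda,M)\xrightarrow{\sim}\{u\in\Psi(M)\mid I_\lambda u=0\},
\end{equation}
where a homomorphism is identified with the image of the highest weight vector. Moreover,
\begin{equation}\label{reg}
\VV^\lambda\otimes_{\zz_\lambda}\Hom_{\gc}(\VV^\lambda,M)\xrightarrow{\sim}M\qquad\text{if }I_\lambda M=0,
\end{equation}
as one sees by applying $\Psi$.

Let $A$ be a vertex algebra with conformal vector $\omega$ and a homomorphism $\AC\to A$, such that the currents are primary of weight one. Then $\Psi(A)$ is a conformal vertex algebra, and $\Psi$ takes $A$-modules to $\Psi(A)$-modules. The conformal vector of $\Psi(A)$ is the class of $\omega+\omega_\Lambda+\partial\hat\rho^\vee$. Here $\omega_\Lambda$ gives $\psi_\alpha$ and $\psi_\alpha^*$ the weights $1$ and $0$, and
\[
\hat h=h+\sum_{\alpha>0}\alpha(h)\,{:}\psi_\alpha\psi^*_\alpha{:}\qquad(h\in\h).
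\]

\subsection{Twisted reduction}\label{twisted}
Let $A$ be as above and $K$-integrable, and let $\nu\in Q^\vee_+$. Following \cite[\S2.1]{AF}, twist the adjoint module of $A\otimes\Lambda$ by Li's operator \cite{Li}
\[
\Delta(z)=z^{-\hat\nu_0}\exp\Big(\sum_{n\geq1}\frac{\hat\nu_n}{n}(-z)^{-n}\Big).
\]
The differential becomes the differential $d_\nu$ attached to the character $e_it^n\mapsto\delta_{n,-\pr{\alpha_i}{\nu}-1}$ of $\n(\!(t)\!)$. Its zeroth cohomology $\Psi_\nu(A)$ is therefore a $\Psi(A)$-module. The fields of $A$ that commute with the currents are not changed by the twist.

At the critical level the fields $\hat h$ commute with each other. The mode $L_1$ of $\omega+\omega_\Lambda$ sends $\hat h$ to $2\rho(h)\one$. Hence $\Delta(z)$ adds $-z^{-1}\hat\nu-z^{-2}\pr{\rho}{\nu}\one$ to the conformal vector, and the weight operator of $\Psi_\nu(A)$ is induced by
\begin{equation}\label{L0}
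L_0+L_0^\Lambda-\hat\rho^\vee_0-\hat\nu_0-\pr{\rho}{\nu}.
\end{equation}
The differential $d_\nu$ and the grading \eqref{L0} make sense for any graded module in $\KL$.

\begin{thm}[{\cite[Theorem 2.1 and \S4]{AF}}]\label{AF}
The complex $(\VV^\lambda\otimes\Lambda,d_\nu)$ has cohomology only in degree $0$. For the grading \eqref{L0},
\[
\ch\Psi_\nu(\VV^\lambda)=\frac{q^{\pr{\rho}{\rho^\vee}}}{\prod_{j\geq1}(1-q^j)^{\operatorname{rk}\g}}\sum_{w\in W}(-1)^{\ell(w)}q^{-\pr{w(\lambda+\rho)}{\nu+\rho^\vee}}.
\]
\end{thm}

By the Weyl character formula for $\check G$, this gives
\begin{equation}\label{ratio}
\ch\Psi_\nu(\VV^\lambda)=\chi_{\nu,\lambda}(q)\,\ch\Psi(\VV^\lambda).
\end{equation}
The lowest term of $\chi_{\nu,\lambda}(q)$ is $q^{-\pr{\lambda+\rho}{\nu}}$, with coefficient $1$.

\subsection{Chiral differential operators}\label{cdo}
The conformal vertex algebra $\DD$ contains two commuting copies of $\AC$. Their centers differ by the diagram automorphism $\tau=-w_0$ \cite{FG1}. We twist the second copy by $\tau$, so that the centers coincide.

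The weight zero subspace of $\DD$ is $\mathcal O(G)$, and $\mathcal O(G)^\lambda:=\mathcal O(G)\cap\DD^\lambda$ is a Peter--Weyl summand. By \cite{AG} and \cite[\S2]{FG4}, $\Gamma^\lambda(\DD)$ is free over $\zz_\lambda$ on the highest weight vector of $\mathcal O(G)^\lambda$.

We label the double cosets of $K$ in $G(\!(t)\!)$ by $\mu\in Q^\vee_+$ as follows: for $g$ in the coset labelled $\mu$, the largest order of pole of $f(g(t))$, $f\in\mathcal O(G)^\lambda$, is $\pr{\lambda}{\mu}$ for every $\lambda$. Let $IC_\mu$ be the irreducible critically twisted $D$-module on the corresponding Schubert variety in $\Gr=G(\!(t)\!)/K$. Let $\DD_\mu$ be the space of global sections of its pull-back to $G(\!(t)\!)$. It is a $\DD$-module, on which the field $f(z)$, $f\in\mathcal O(G)$, acts as multiplication by the function $g\mapsto f(g(z))$.

\begin{thm}\label{satake}
\begin{enumerate}
\item \textup{(\cite{AG,MV})} The category $\CC_2$ of $K^2$-integrable $\DD$-modules is equivalent to the category of $K$-equivariant critically twisted $D$-modules on $\Gr$. It is semisimple, and its simple objects are the $\DD_\mu$.
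\item \textup{(\cite[\S5]{BD})} The space $\Gamma^0(\DD_\mu)=\Gamma(\Gr,IC_\mu)^K$ is a projective $\zz$-module of rank $\dim\check E_\mu$.
\end{enumerate}
\end{thm}

We use the chiral Kashiwara lemma in the following form. The case $\lambda=0$ is due to \cite{FG1}. The general statement appears in \cite[\S2]{FG4}, and it is proved in \cite[\S4]{CF} by modifying the center at a point. It involves only the subalgebra $\DD^0$, which does not depend on the isogeny class of $G$.

\begin{thm}\label{kash}
For $N\in\CC_2$ there are canonical isomorphisms of $\gc^{\,2}$-modules, compatible with $L_0$,
\[
\gr_kN^\lambda\simeq F_0N^\lambda\otimes_{\zz_\lambda}\Sym^k_{\zz_\lambda}\Omega_\lambda.
\]
\end{thm}

\subsection{The algebras $\VS_b$}
We need the following part of Arakawa's construction.

\begin{thm}[\cite{A}]\label{arakawa}
There are conformal vertex algebras $\VS_b$, $b\geq2$, with homomorphisms $\AC^{\otimes b}\to\VS_b$, such that:
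\begin{enumerate}
\item $\VS_b$ is $K^b$-integrable, and the currents are primary of weight one;
\item the $b$ maps $\zz\to\VS_b$ coincide;
\item $\VS_2=\DD$, and $\Psi(\VS_{b+1})\simeq\VS_b$ as conformal vertex algebras over $\AC^{\otimes b}$.
\end{enumerate}
\end{thm}

As for $\DD$, we have twisted copies of $\AC$ by $\tau$ where necessary to obtain (2). Here and below, $\Psi$ and $\Psi_\nu$ are applied to the last copy.

\section{Twisted global sections for $\VS_b$}\label{s2}

\subsection{}
Let $\KL_b$ be the category of $K^b$-integrable modules over $b$ commuting copies of $\gc$ on which the $b$ actions of $\ZZ$ coincide. Every object of $\CC_b$ lies in $\KL_b$. For $M\in\KL_b$, the space $\Gamma^\lambda(M)$ is a $\zz_\lambda$-module. It consists of the vectors that have $\h$-weight $\lambda$ and are killed by $\n+t\g[[t]]$, for each of the $b$ copies. In particular $\Gamma^0(M)=M^{K^b}$.

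For $b\geq3$, reduction gives exact and faithful functors $\KL_b\to\KL_{b-1}$ and $\CC_b\to\CC_{b-1}$.

\begin{lemma}\label{gamma}
For $b\geq3$ and $M\in\KL_b$, the map $m\mapsto[m]$ is an isomorphism of $\zz_\lambda$-modules $\Gamma^\lambda(M)\to\Gamma^\lambda(\Psi M)$. It lowers weights by $\pr{\lambda}{\rho^\vee}$.
\end{lemma}

\begin{proof}
The isomorphism \eqref{hom} for the last copy commutes with the other $b-1$ copies. Take highest weight vectors of $\h$-weight $\lambda$ for those copies on both sides. Any such vector in $\Psi M$ is killed by $I_\lambda$, because the actions of $\ZZ$ coincide. So we obtain all of $\Gamma^\lambda(\Psi M)$. The shift of weights is \eqref{L0} with $\nu=0$.
\end{proof}

By the lemma and \S\ref{cdo},
\begin{equation}\label{vac}
\Gamma^\lambda(\VS_b)=\zz_\lambda v_\lambda\simeq\zz_\lambda,\qquad\text{with }v_\lambda\text{ of weight }(b-2)\pr{\lambda}{\rho^\vee},\quad v_0=\one.
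\end{equation}

\begin{cor}\label{gen}
The functors $\Gamma^\lambda$ are exact on $\CC_b$. Every $M\in\CC_b$ is generated by $\Gamma^0(M)$.
\end{cor}

\begin{proof}
We have $\Gamma^\lambda\simeq\Gamma^\lambda\circ\Psi^{b-2}$. By Theorem \ref{satake}, $\Gamma^\lambda$ is exact on $\CC_2$, and $\Gamma^0$ kills no non-zero object of $\CC_2$. The same therefore holds on $\CC_b$. If $M_1\subset M$ is the submodule generated by $\Gamma^0(M)$, then $\Gamma^0(M/M_1)=0$, so $M_1=M$.
\end{proof}

\subsection{The Kashiwara lemma}
Let $\WW^\lambda_b=\VV^\lambda\otimes_{\zz_\lambda}\cdots\otimes_{\zz_\lambda}\VV^\lambda$, with $b$ factors. It is a graded free $\zz_\lambda$-module.

\begin{prop}\label{kashb}
For $M\in\CC_b$ there are isomorphisms of $\gc^{\,b}$-modules, compatible with $L_0$,
\[
\gr_kM^\lambda\simeq\WW_b^\lambda\otimes_{\zz_\lambda}\Gamma^\lambda(M)\otimes_{\zz_\lambda}\Sym^k_{\zz_\lambda}\Omega_\lambda.
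\]
If $L_0$ is semisimple on $M$, and one of $M^\lambda$, $\Gamma^\lambda(M)$ has finite-dimensional weight spaces and weights bounded below, then so does the other, and
\begin{equation}\label{chblock}
\ch M^\lambda=\ch\Gamma^\lambda(M)\cdot\ch\WW_b^\lambda.
\end{equation}
\end{prop}

\begin{proof}
The module $\gr_kM^\lambda$ is killed by $I_\lambda$. Applying \eqref{reg} to each copy in turn gives
\[
\gr_kM^\lambda\simeq\WW_b^\lambda\otimes_{\zz_\lambda}\Gamma^\lambda(\gr_kM^\lambda).
\]
Put $N=\Psi^{b-2}M$. The submodule $F_kM^\lambda$ is the largest one killed by $I_\lambda^{k+1}$, and $\Psi$ is a $\ZZ$-linear equivalence. Hence $\Psi^{b-2}\gr_kM^\lambda=\gr_kN^\lambda$. Lemma \ref{gamma} and Theorem \ref{kash} now give
\[
\Gamma^\lambda(\gr_kM^\lambda)\simeq\Gamma^\lambda(\gr_kN^\lambda)\simeq\Gamma^\lambda(N)\otimes_{\zz_\lambda}\Sym^k\Omega_\lambda\simeq\Gamma^\lambda(M)\otimes_{\zz_\lambda}\Sym^k\Omega_\lambda.
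\]
The two shifts of weights cancel. Finally, $\Sym_{\zz_\lambda}\Omega_\lambda$ is free over $\zz_\lambda$ and has character $(\ch\zz_\lambda)^2$. This gives \eqref{chblock}.
\end{proof}

Together with \eqref{vac}, this recovers the character formula of \cite{A}:
\begin{equation}\label{chV}
\ch\VS_b^\lambda=q^{(b-2)\pr{\lambda}{\rho^\vee}}(\ch\zz_\lambda)^{2-b}\prod_{k=1}^b\ch\VV^\lambda_{(k)},
\end{equation}
where the subscript indicates the copy of $\gc$. In particular, for even $b\geq4$ the algebra $\VS_b$ is a $\bZ$-graded vertex operator algebra of CFT type.

\subsection{The modules $M_\nu$}\label{vortex}
Define $M_\nu=\Psi_\nu(\VS_{b+1})$. By \S\ref{twisted} it is a module over $\Psi(\VS_{b+1})=\VS_b$, on which $L_0$ is semisimple. The twist does not affect the first $b$ copies of $\gc$. Hence $M_\nu\in\CC_b$ and $M_\nu^\lambda=\Psi_\nu(\VS^\lambda_{b+1})$.

\begin{prop}\label{char}
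We have
\[
\ch M_\nu^\lambda=\chi_{\nu,\lambda}(q)\ch\VS_b^\lambda,\qquad \ch\Gamma^\lambda(M_\nu)=\chi_{\nu,\lambda}(q)\,q^{(b-2)\pr{\lambda}{\rho^\vee}}\ch\zz_\lambda.
\]
\end{prop}

\begin{proof}
By Proposition \ref{kashb} and \eqref{vac}, $\gr_k\VS_{b+1}^\lambda$ is the tensor product over $\zz_\lambda$ of the last copy of $\VV^\lambda$ with a free $\zz_\lambda$-module. Choose a basis of the latter that is homogeneous for $L_0$ and $\h^b$, and let $B_k$ be its span. As a graded module over the last copy of $\gc$ and over $\h^b$, we then have $\gr_k\VS_{b+1}^\lambda\simeq\VV^\lambda\otimes B_k$.

By Theorem \ref{AF}, the twisted cohomology of each $\gr_k$ lies in degree $0$. The long exact sequences and passage to the direct limit give
\[
\ch M_\nu^\lambda=\ch\Psi_\nu(\VV^\lambda)\sum_k\ch B_k.
\]
Comparing with the case $\nu=0$ by \eqref{ratio} gives the first formula. The second follows from \eqref{chblock} and \eqref{vac}.
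\end{proof}

\section{Proof of the Main Theorem}\label{s3}

\subsection{}
Theorem \ref{FG} controls homomorphisms of $\gc$-modules, whereas a $\VS_b$-module structure consists of fields. On a $K$-invariant vector, a field can be converted into a family of homomorphisms. This is a version of the usual skew-symmetry argument for vacuum-like vectors.

In the next lemma $\gc$ denotes the last copy. For $N\in\CC_b$, call a linear map $\eta:\VS_b\to N(\!(z)\!)$ \emph{covariant} if
\[
\eta(x_na)=\sum_{j\geq0}\binom nj(-z)^jx_{n-j}\,\eta(a)\qquad(x\in\g,\ n\in\bZ,\ a\in\VS_b).
\]

\begin{lemma}\label{cov}
\begin{enumerate}
\item If $m\in N$ is killed by $\g[[t]]$, then $a\mapsto Y(a,z)m$ is covariant.
\item If $\eta$ is covariant, then each coefficient of $e^{-zT}\eta$ is a $\gc$-homomorphism $\VS_b\to N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the iterate formula
\[
Y(x_na,z)=\sum_{j\geq0}\binom nj\Big((-z)^jx_{n-j}Y(a,z)-(-z)^{n-j}Y(a,z)x_j\Big).
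\]
For (2), the relation $[T,x_n]=-nx_{n-1}$ gives $e^{zT}x_ne^{-zT}=\sum_j\binom nj(-z)^jx_{n-j}$. Hence $e^{-zT}\eta(x_na)=x_ne^{-zT}\eta(a)$.
\end{proof}

\begin{prop}\label{ff}
For $b\geq3$, the functor $\Psi:\CC_b\to\CC_{b-1}$ is fully faithful.
\end{prop}

\begin{proof}
Faithfulness follows from Theorem \ref{FG}. Let $M,N\in\CC_b$, and let $f:\Psi M\to\Psi N$ be $\VS_{b-1}$-linear. Then $f$ is $\ZZ$-linear. By Theorem \ref{FG}, $f=\Psi(\tilde f)$ for a map $\tilde f:M\to N$ that is linear over the last copy of $\gc$. We must show that $\tilde f$ is $\VS_b$-linear.

Fix $m\in\Gamma^0(M)$ and put
\[
\eta(a)=Y(a,z)\tilde f(m)-\tilde f\big(Y(a,z)m\big).
\]
By Lemma \ref{cov}, $\eta$ is covariant, and the coefficients $\theta_k$ of $e^{-zT}\eta$ are $\gc$-homomorphisms $\VS_b\to N$.

We compute $\Psi(\theta_k)$. Let $T_\Lambda$ be the translation operator of $\Lambda$, so that $Y(u,z)\one=e^{zT_\Lambda}u$ for $u\in\Lambda$. For $c\in\VS_b\otimes\Lambda$ we then have
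\[
\sum_k(\theta_k\otimes1)(c)\,z^k=e^{-z(T+T_\Lambda)}\Big(Y(c,z)(\tilde f(m)\otimes\one)-(\tilde f\otimes1)Y(c,z)(m\otimes\one)\Big).
\]
Suppose that $c$ is a cocycle of degree $0$, with class $\bar c\in\VS_{b-1}$. The expression in parentheses is then a series of cocycles with class
\[
Y(\bar c,z)f([m])-f\big(Y(\bar c,z)[m]\big)=0.
\]
The operator $T+T_\Lambda$ commutes with $d$, so $\Psi(\theta_k)=0$ for all $k$. Theorem \ref{FG} gives $\theta_k=0$, and hence $\eta=0$. Thus
\[
a_{(n)}\tilde f(m)=\tilde f(a_{(n)}m)\qquad(a\in\VS_b,\ n\in\bZ,\ m\in\Gamma^0(M)).
\]

Let $L\subset M\oplus N$ be the span of the vectors $a_{(n)}(m,\tilde f(m))$ for such $a,n,m$. It is a $\VS_b$-submodule by \cite[Proposition 4.5.6]{LL}. We have just shown that it is contained in the graph of $\tilde f$. By Corollary \ref{gen} it projects onto $M$, so it equals the graph. Therefore $\tilde f$ is $\VS_b$-linear.
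\end{proof}

\subsection{}
The remaining step is the following statement, which is proved in Section \ref{s4}.

\begin{prop}\label{ident}
For $b\geq2$ and $\nu\in Q^\vee_+$, we have $\Psi^{b-2}M_\nu\simeq\DD_\nu$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The functor $\Psi^{b-2}:\CC_b\to\CC_2$ is fully faithful by Proposition \ref{ff}, and it commutes with direct sums. By Proposition \ref{ident} and Theorem \ref{satake} it is essentially surjective. This proves (1). Part (2) follows from (1), Corollary \ref{gen} and Proposition \ref{char}.

By Proposition \ref{char} and \eqref{chV}, the block $M_\nu^\lambda$ has finite-dimensional weight spaces, and its lowest weight is
\begin{equation}\label{lowest}
\pr{\lambda}{(b-2)\rho^\vee-\nu}-\pr{\rho}{\nu}.
\end{equation}
Suppose that \eqref{window} holds. Then only finitely many blocks have weights below a given bound, so $M_\nu$ is ordinary. The minimum of \eqref{lowest} is attained only at $\lambda=0$, where the lowest weight space is one-dimensional.

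Suppose that \eqref{window} fails for $\varpi_i$. Then each block $M_\nu^{n\varpi_i}$, $n\geq0$, contains a vector whose weight lies in $\frac12\bZ$ and is at most $-\pr{\rho}{\nu}$. So $M_\nu$ is not ordinary.

Finally, let $M$ be a grading-restricted generalized module. Each vector generates a finite-dimensional $\g[[t]]^b$-module, on which $(t\g[[t]])^b$ acts nilpotently. As $G$ is simply connected, $M\in\CC_b$. By (1), $M$ is a direct sum of modules $M_\nu$, all of which satisfy \eqref{window}. There are finitely many such $\nu$, and each has finite multiplicity because the weight spaces of $M$ are finite-dimensional.
\end{proof}

\section{Proof of Proposition \ref{ident}}\label{s4}

\subsection{}
Put $N_\nu=\Psi^{b-2}M_\nu\in\CC_2$. The operator $L_0$ is semisimple on $N_\nu$. By Lemma \ref{gamma} and Proposition \ref{char},
\begin{equation}\label{chN}
\ch\Gamma^\lambda(N_\nu)=\chi_{\nu,\lambda}(q)\ch\zz_\lambda.
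\end{equation}
By \eqref{chblock}, the lowest weight of the block $N_\nu^\lambda$ is therefore $-\pr{\lambda+\rho}{\nu}$. We first show that these numbers bound the support of $N_\nu$ in $\Gr$.

\begin{lemma}\label{support}
If $\DD_\mu$ is a direct summand of $N_\nu$, then $\nu-\mu$ is a non-negative integral combination of simple coroots.
\end{lemma}

\begin{proof}
Choose a non-zero vector $m\in\Gamma^0(\DD_\mu)$ of some weight $h$. For $\lambda\in P_+$, let $p$ be the largest order of pole of $f(z)m$, $f\in\mathcal O(G)^\lambda$.

The vector $m$ is a non-zero section of the irreducible $D$-module $IC_\mu$, so its support is the whole Schubert variety. A function on $G(\!(t)\!)$ that kills $m$ therefore vanishes on the double coset labelled $\mu$. This applies to the modes $f_{(k)}$ with $k\geq p$. By our labelling, $\pr{\lambda}{\mu}\leq p$.

Now choose $f\in\mathcal O(G)^\lambda$ with $f_{(p-1)}m\neq0$. Since $f$ has weight $0$, this vector has weight $h-p$. It is the leading coefficient of $e^{-zT}f(z)m$. By Lemma \ref{cov}, it is the image of $f\in\DD^\lambda$ under a $\gc$-homomorphism, so it lies in $N_\nu^\lambda$. Hence $h-p\geq-\pr{\lambda+\rho}{\nu}$.

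Combining the two inequalities gives
\[
\pr{\lambda}{\mu-\nu}\leq h+\pr{\rho}{\nu}\qquad\text{for all }\lambda\in P_+.
\]
The right side does not depend on $\lambda$. Taking $\lambda=n\varpi_i$ with $n\to\infty$ gives $\pr{\varpi_i}{\nu-\mu}\geq0$ for all $i$.
\end{proof}

\subsection{}
We prove that $N_\nu\simeq\DD_\nu$ by induction on $\pr{\rho}{\nu}$. By Theorem \ref{satake}, $N_\nu$ is a direct sum of modules $\DD_\mu$.

Consider a summand with $\mu\neq\nu$. By Lemma \ref{support}, $\pr{\rho}{\mu}<\pr{\rho}{\nu}$, so $\DD_\mu\simeq N_\mu$ by induction. Its block $\DD_\mu^0$ has lowest weight $-\pr{\rho}{\mu}>-\pr{\rho}{\nu}$. Since the weight $-\pr{\rho}{\nu}$ occurs in $N_\nu^0$, at least one summand is $\DD_\nu$.

For each summand, the $\zz$-module $\Gamma^0(\DD_\mu)$ is projective, graded and bounded below. Hence it is graded free, of rank $\dim\check E_\mu>0$. By \eqref{chN}, the total rank of $\Gamma^0(N_\nu)$ is $\chi_{\nu,0}(1)=\dim\check E_\nu$. One copy of $\DD_\nu$ accounts for this rank, so there are no other summands. This proves Proposition \ref{ident}. \qed

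\section{Failure of associativity}\label{s5}

\subsection{}
Intertwining operators among ordinary modules are \emph{associative} if the following holds. Given ordinary modules $W_1,\dots,W_5$ and intertwining operators $\YY_1$, $\YY_2$ of types $\binom{W_4}{W_1\,W_5}$, $\binom{W_5}{W_2\,W_3}$, there are an ordinary module $W_6$ and intertwining operators $\YY^1$, $\YY^2$ of types $\binom{W_4}{W_6\,W_3}$, $\binom{W_6}{W_1\,W_2}$ such that
\begin{equation}\label{assoc}
\langle w_4',\YY_1(w_1,z_1)\YY_2(w_2,z_2)w_3\rangle=\langle w_4',\YY^1(\YY^2(w_1,z_1-z_2)w_2,z_2)w_3\rangle.
\end{equation}
Here $w_i\in W_i$, $w_4'$ lies in the contragredient module $W_4'$, and both sides converge absolutely for $|z_1|>|z_2|>|z_1-z_2|>0$. In a vertex tensor category this is the property that the associativity isomorphisms express \cite{HLZ}.

\subsection{Proof of Theorem \ref{counter}(1)}\label{selfdual}
Write $V=\VS_b$. Since $b$ is even, all weights of the modules $M_\nu$ are integers. The contragredient $V'$ is a simple ordinary module of lowest weight $0$, so Theorem \ref{main}(3) gives $V'\simeq V$.

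Among the solutions of \eqref{window}, choose $\nu$ with $h=\pr{\rho}{\nu}$ maximal. Then $h\geq1$, and \emph{every ordinary module has weights at least $-h$}. Put $M=M_\nu$. Let $\phi\in M$ and $\phi'\in M'$ be vectors of weight $-h$ with $\langle\phi',\phi\rangle=1$. They span the lowest weight spaces, so both are $K^b$-invariant.

Let $\YY_1(m,z)a=e^{zT}Y(a,-z)m$, an intertwining operator of type $\binom{M}{M\,V}$. Let $\YY_2$ be its adjoint \cite[\S5.5]{FHL}, which has type $\binom{V'}{M\,M'}$. The definition of the adjoint gives
\[
\langle\YY_2(\phi,z)\phi',\one\rangle=\langle\phi',\YY_1((-z^{-2})^{L_0}\phi,z^{-1})\one\rangle=(-1)^hz^{2h}.
\]
Identify $V'$ with $V$ and rescale $\YY_2$. We obtain
\[
\YY_2(\phi,z)\phi'=\sum_{k\geq0}s_kz^{k+2h},\qquad s_0=\one,
\]
where $s_k\in V$ has weight $k$. By the commutator formula each $s_k$ is $K^b$-invariant, so $s_k\in\zz$ by \eqref{vac}.

Since $\phi$ is killed by $\g[[t]]$, the series $Y(s,z)\phi$ has no pole for $s\in\AC$. Thus all coefficients of $\YY_1(\phi,z_1)s_k$ have weight at least $k-h$. For $k>0$ they pair to zero with $\phi'$. Hence
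\begin{equation}\label{product}
\langle\phi',\YY_1(\phi,z_1)\YY_2(\phi,z_2)\phi'\rangle=z_2^{2h}.
\end{equation}

Suppose that \eqref{assoc} holds for $\YY_1$ and $\YY_2$, and put $x=z_1-z_2$. As $L_0$ is semisimple on all the modules, no logarithms occur, and
\[
\YY^2(\phi,x)\phi=\sum_{n\geq-h}w_nx^{n+2h},
\]
where $w_n\in W_6$ has weight $n$. By homogeneity, $\langle\phi',\YY^1(w_n,z_2)\phi'\rangle=c_nz_2^{-n}$ for some $c_n\in\bC$. So \eqref{assoc} and \eqref{product} give
\[
1=\sum_{n\geq-h}c_n\,(x/z_2)^{n+2h}
\]
for $x/z_2$ in a non-empty open set. The right side is a convergent power series in $x/z_2$. Its constant term is zero, because $n+2h\geq h\geq1$. This is a contradiction. \qed

\section{The case $G=SL_2$}\label{s6}

Let $G=SL_2$, let $b\geq6$ be even, and write $V=\VS_b$. We know that $V$ is of CFT type by \eqref{chV}, simple by Theorem \ref{main}, and self-dual by \S\ref{selfdual}. To prove Theorem \ref{counter}(2), it remains to check finite strong generation, the finiteness of the set of leaves, and the claim on $C_1$-cofiniteness. We identify $P_+$ with $\bZ_{\geq0}$.

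\subsection{}
Let $H$ be the sum of the zero modes of the simple coroot $\alpha^\vee$ over the $b$ copies, and put
\[
\delta=L_0-\frac{b-2}{2b}H.
\]
The vector $v_n$ of \eqref{vac} has $\delta=0$. Each lowering operator in $\g$ and each negative mode of a current strictly increases $\delta$, since $(b-2)/b<1$. So \eqref{chV} shows that
\begin{equation}\label{delta}
\delta\geq0\text{ on }V,\qquad\ker\delta=\bigoplus_{n\geq0}\bC v_n.
\end{equation}
Let $V^n_{top}\simeq(\bC^{n+1})^{\otimes b}$ be the lowest weight space of the block $V^n$. It is generated by $v_n$ under $\g^b$. The following generators were predicted in \cite{BPRR}.

\begin{prop}
The algebra $V$ is strongly generated by the currents, the conformal vector and $V^1_{top}$.
\end{prop}

\begin{proof}
Let $U$ be the span of the normally ordered monomials in these vectors and their derivatives. It is stable under the modes $x_{-m}$ for $m\geq0$, and under $L_{-m}$ for $m\geq1$.

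We first show that $V^n_{top}\subset U$. The vectors killed by all copies of $\n[[t]]$ form a vertex subalgebra of $V$. On it, the $(b-2)$-fold iterate of $a\mapsto[a]$ is a homomorphism to $\DD$. By Lemma \ref{gamma} it sends $v_1$ to a non-zero function $f\in\mathcal O(G)$. Hence it sends $((v_1)_{(-1)})^n\one$ to $f^n\neq0$. By \eqref{delta}, $((v_1)_{(-1)})^n\one$ is a non-zero multiple of $v_n$. So $V^n_{top}\subset U$.

It now suffices to show that $V^n$ is generated by $V^n_{top}$ under the negative modes of the currents and of the Virasoro field. Let $S_l$ be the modes of the Segal--Sugawara field. We use the following standard facts (see \cite{F}). The algebra $\zz_n$ is the polynomial algebra on the $S_{-k}$ with $k\geq1$, $k\neq n+1$. On $\VV^n$ we have $S_0=n(n+2)/4$ and $S_l=0$ for $l>0$. Finally,
\[
[L_k,S_l]=(k-l)S_{k+l}-\tfrac12(k^3-k)\delta_{k+l,0}.
\]
Since $L_k$ acts on $\ZZ$ by a derivation, it preserves the blocks. The blocks are the generalized eigenspaces of $S_0$, which is self-adjoint for the invariant bilinear form of $V$. So this form is non-degenerate on each weight space of $V^n$. By duality, it suffices to show that a vector $v\in V^n$ killed by all positive modes of the currents and of the Virasoro field lies in $V^n_{top}$.

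The space of such vectors is graded and $\g^b$-stable. We may therefore assume that $v$ is homogeneous and is a highest weight vector for $\g^b$. As $v$ lies in the block $V^n$, its $\h$-weight is $n$ for each copy. Thus $v\in\Gamma^n(V)$, and $v=Pv_n$ with $P\in\zz_n$ by \eqref{vac}. If $P$ is not constant, let $k$ be the largest index such that $S_{-k}$ occurs in $P$. The commutation relation gives
\[
L_kv=\frac k2\big((n+1)^2-k^2\big)\frac{\partial P}{\partial S_{-k}}\,v_n.
\]
This is non-zero because $k\neq n+1$, a contradiction. So $P$ is constant.
\end{proof}

\subsection{}
By \cite{A}, the associated variety of $\VS_b$ is isomorphic, as a Poisson variety, to the Moore--Tachikawa variety $W^b_G$ of \cite{BFN}. These varieties satisfy $W_G^{b+1}\simeq(W_G^b\times W_G^3)/\!/\!/G$, and $W^3_{SL_2}=(\bC^2)^{\otimes3}$; see \cite[\S1]{A}. Hence $W^b_{SL_2}$ is the Hamiltonian reduction of a symplectic vector space by the reductive group $SL_2^{b-3}$.

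Such a reduction has finitely many symplectic leaves. By the symplectic slice theorem \cite{Lo}, they are the components of the strata defined by the stabilizer type of closed orbits. Thus $V$ is quasi-lisse.

\subsection{}
Let $M=M_{k\alpha^\vee}$ be ordinary, with $k\geq1$, and suppose that it is $C_1$-cofinite. Then $M$ is spanned by vectors $a^1_{(-1)}\cdots a^r_{(-1)}u$, where $a^i\in V$ and $u$ runs over a finite set of eigenvectors of $L_0$ and $H$. Since $\delta$ is additive under $(-1)$-products, \eqref{delta} shows that $\delta$ is bounded below on $M$.

On the other hand, by Proposition \ref{char}, $\Gamma^n(M)$ contains a non-zero vector of weight $n(b-2)/2-k(n+1)$, on which $H=bn$. This vector has $\delta=-k(n+1)$, and $n$ is arbitrary. So $M$ is not $C_1$-cofinite. This completes the proof of Theorem \ref{counter}. \qed

\end{document}
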